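\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\Z{\mathbb{Z}}\def\R{\mathbb{R}}\def\C{\mathbb{C}}\def\A{\mathbb{A}}\def\E{\mathcal{E}}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Real}{Re}\DeclareMathOperator{\Res}{Res}
\newcommand{\tGL}{\widetilde{\GL}}
\begin{document}

\title[Unconditional doubling for coverings]{Unconditional doubling constructions for coverings of the symplectic group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kaplan's doubling integral for the $m$-fold covering of $\Sp_{2n}$ depends on two conjectures about coverings of general linear groups, and it was factored only at the unramified places. We make the construction unconditional and Eulerian at every place, in all ranks and degrees, over number fields containing the $2m$-th roots of unity. It represents the twist by an arbitrary cuspidal representation of the linear group $\GL_k$. The twist by any genuine cuspidal representation is a product of shifts of one such $L$-function. We also determine exactly when the two conjectures are true. They fail in some ranks for every $m>2$.
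\end{abstract}
\maketitle

\section*{Introduction}
Shimura's correspondence takes most cusp forms of half-integral weight to cusp forms, but it takes the unary theta series of weight $3/2$ to Eisenstein series. Gelbart and Piatetski-Shapiro \cite{GPS} studied these exceptions on the double covering of $\GL_2$, where they are distinguished by having unique Whittaker models. Kazhdan and Patterson \cite{KP} found representations with this property on coverings of every degree. Suzuki \cite{Suz} proposed a general construction of such representations from cusp forms.

These representations are the input for the doubling method on covering groups. In \cite{Kap}, Kaplan obtained an integral representation for tensor product $L$-functions of coverings of $\Sp_{2n}$, granted two conjectures which produce them. In this work we remove both conjectures. They cannot simply be proved, because analogs of the forms of weight $3/2$ violate them.

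\subsection{The linear case}
Let $\pi$ and $\sigma$ be cuspidal representations of $\Sp_{2n}(\A)$ and $\GL_k(\A)$, and put $c=2n$. Extending \cite{PSR}, Cai, Friedberg, Ginzburg and Kaplan \cite{CFGK} represented $L^S(s,\pi\times\sigma)$ using a Siegel Eisenstein series on $\Sp_{2kc}$. The series is induced from the Speh representation attached to $c$ copies of $\sigma$. This representation is of type $(k,c)$: its largest Fourier coefficient belongs to the unipotent orbit $(k^c)$, and the corresponding local functionals are unique. Uniqueness holds at all places \cite{CFGoK}, so the integral is an Euler product.

\subsection{Doubling for coverings}
Let $m>2$ and let $F$ be a number field with $\mu_{2m}\subset F$. Put $r=m$ for odd $m$ and $r=m/2$ for even $m$. Denote by $\tGL_N$ the preimage of the Siegel Levi subgroup in $\Sp_{2N}^{(m)}$. This is the group $\GL_N^{(m,r)}$ of \cite{Kap}. The integral now requires a representation of type $(rk,c)$ of $\tGL_{rkc}(\A)$. Kaplan starts with a genuine unitary cuspidal representation $\tau$ and assumes the following \cite[\S2.4]{Kap}. Here $\tau[s]=|\det|^{s/r}\tau$.
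\begin{enumerate}
\item[(K1)] At each place $\nu$, the intertwining operator on $\tau_\nu[s/2]\times\tau_\nu[-s/2]$ is holomorphic for $\Real(s)\geq1$. For $1<l\leq r$, the long intertwining operator on $\tau_\nu[\frac{l-1}2]\times\dots\times\tau_\nu[\frac{1-l}2]$ has irreducible image.
\item[(K2)] $L^S(s,\tau\times\tau^\vee)$ has a simple pole at $s=1$, and neither zeros nor poles for $\Real(s)>1$.
\end{enumerate}
He verifies them in rank one, and for the degrees $m\leq2$ which we have excluded. Following conjectures of Suzuki \cite{Suz} and Ginzburg \cite{Gin}, Cai \cite{Cai} suggested starting from the linear group $\GL_k$ instead. Our main result treats both kinds of twist.

\begin{theorem*}[Theorems~\ref{thm:speh} and \ref{thm:main}]
Let $\sigma$ be any unitary cuspidal representation of $\GL_k(\A)$. For each $c\geq1$ it gives rise to an irreducible automorphic representation of $\tGL_{rkc}(\A)$ which is of type $(rk,c)$ globally and at every place. For any genuine cuspidal representation $\pi$ of $\Sp_{2n}^{(m)}(\A)$, the resulting doubling integral is a product of local integrals over all places. With unramified data the local integral equals
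\[
L(s+1/2,\pi_\nu\times\sigma_\nu)/b(s,\sigma_\nu),
\]
where $b$ is given by \eqref{eq:b}. Moreover, for every genuine unitary cuspidal representation $\tau$ of $\tGL_N(\A)$ there are a common divisor $d=d(\tau)$ of $r$ and $N$, and a cuspidal $\sigma$ with $k=N/d$, such that
\begin{equation}\label{eq:shift}
L^S(s,\pi\times\tau)=\prod_{j=1}^{d}L^S(s+\tfrac{d+1}2-j,\pi\times\sigma).
\end{equation}
\end{theorem*}

When $d(\tau)=1$ the integral is Kaplan's. The second result settles his conjectures.

\begin{theorem*}[Theorem~\ref{thm:conj}]
If $d(\tau)=1$ then \textup{(K1)} and \textup{(K2)} hold. If $d(\tau)>1$ then \textup{(K2)} is false. The conjectures hold for all $\tau$ on $\tGL_N(\A)$ if and only if $\gcd(r,N)=1$.
\end{theorem*}

We retain the hypothesis $\mu_{2m}\subset F$ of \cite{Kap}. For odd $m$ it is already needed for the covering to exist. For even $m$ we do not remove it.

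\subsection{Further background}
The unfolding and the reductions in the unramified computation are Kaplan's, and we quote them. Our task is to construct the inducing representation.

For this we need the Satake parameters of $\tau$. On the coverings of \cite{KP}, global correspondences were obtained by Flicker \cite{Fl1} in rank two, by Flicker and Kazhdan \cite{FK,FK2} in the presence of supercuspidal components, and by Mezo \cite{Mez} under a condition on the degree. We can afford none of these restrictions. We combine the regular test functions of \cite{Fl2} with the multipliers of Beuzart-Plessis, Liu, Zhang and Zhu \cite{BLZZ}, and compare rates of growth. No weighted orbital integrals need to be matched. The power map, its sign and the descent in the fundamental lemma are adapted from \cite{FK}.

To pass from almost all places to all places we extend an argument used for Whittaker models in \cite{GPS,KP}. When $k=1$ and $d>1$, $\tau$ is a cuspidal theta representation. Such representations were constructed in ranks two and three in \cite{GPS,PPS}, and the divisibility $d\mid r$ appears in this case in the work of Friedberg and Ginzburg \cite{FG}.

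\subsection{Description of the contents by section}
Section~\ref{sec:prelim} collects the preliminaries. In \S\ref{sec:satake} we determine the Satake parameters of genuine cuspidal representations. In \S\ref{sec:speh} we construct the $(rk,c)$ representations and decide (K1) and (K2). The integral is treated in \S\ref{sec:integral}.

\section{Preliminaries}\label{sec:prelim}
\subsection{The groups}\label{groups}
Our assumptions make $F$ totally complex. In local statements $F$ denotes one of its completions, $K$ is the standard maximal compact subgroup, and $\mathcal O,\varpi,q$ have their usual meanings. We use the realization of $\tGL_N$ and its splittings from \cite[\S1.7]{Kap}. The blocks of a Levi subgroup commute in $\tGL_N$ and are permuted by block permutation matrices. Thus normalized induction $\tau_1\times\tau_2$ is defined as in the linear case.

On the diagonal torus the cocycle is $\prod_i(t_i,t_i')_m^{-1}$. On a maximal torus $E^*$, with $E$ an \'etale algebra, \cite[Proposition~0.1.5]{KP} applied in $\GL_{2N}$ gives the commutator
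\begin{equation}\label{eq:comm}
[x,y]=(x,y)_{E,m}^{-2}.
\end{equation}
This is a Hilbert symbol of order $r$.

Write $\tau[s]=|\det|^{s/r}\tau$ on the covering and $\sigma[s]=|\det|^s\sigma$ on the linear group. For a Levi subgroup $M$, let $A_M\cong\R_{>0}^j$ be the usual central subgroup of $M(\A)$. Cuspidal representations are irreducible and unitary. After a twist we may assume, and do, that they are trivial on $A_M$.

A Satake parameter is a multiset $t$ of nonzero complex numbers. The \emph{height} of $x\in t$ is $\log_q|x|$. Put
\[
t\{d\}=\{xq^{(d+1)/2-j}:x\in t,\ 1\leq j\leq d\}.
\]
We use the following facts about linear cuspidal representations \cite{JS,Sha,MW2}.
\begin{itemize}
\item The heights of $t_{\sigma,\nu}$ lie in $(-\frac12,\frac12)$.
\item For $\Real(s)\geq1$, $L^S(s,\sigma\times\sigma'^\vee)$ is nonzero, and it is holomorphic except for a simple pole at $s=1$ when $\sigma=\sigma'$.
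\item Almost all Satake parameters of $\sigma_1[s_1]\times\dots\times\sigma_j[s_j]$ determine the factors up to order.
\item The discrete spectrum consists of the Speh representations $\sigma\{d\}$, with parameters $t_{\sigma,\nu}\{d\}$.
\end{itemize}

\subsection{The power map}\label{power}
Let $F$ be local, and let $\delta\in\GL_N$ be such that $\delta^r$ is regular semisimple. Put $E=F[\delta]$. We define a lift $\delta^\natural\in\tGL_N$ of $\delta^r$. For odd $m$ take $\delta^\natural=\tilde\delta^r$, with any lift $\tilde\delta$.

For even $m$, the quotient $\Sp_{2N}^{(m)}/\mu_r$ is the metaplectic double covering. The Schr\"odinger model provides a character $\chi_\psi$ of $\tGL_N$. With a suitable normalization of the additive character, it is given on the torus by $\langle t,\epsilon\rangle\mapsto\epsilon^r\prod_i\gamma_\psi(t_i)$, where $\gamma_\psi$ is the Weil factor. Its values are $\pm1$, since $-1$ is a square. It is trivial on $K$ at almost all places, and globally on the rational points. Choose $\tilde\delta\in\ker\chi_\psi$ and put $\delta^\natural=\epsilon(\delta)\tilde\delta^r$, where
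\[
\epsilon(\delta)=\begin{cases}1&r\text{ odd},\\ \gamma_\psi(\det\delta)\,(\delta,p_\delta(-\delta))_{E,2}&r\text{ even}.\end{cases}
\]
Here $p_\delta$ is the characteristic polynomial. The map $\delta\mapsto\delta^\natural$ is continuous and commutes with conjugation.

\begin{lemma}\label{lem:power}
\begin{enumerate}
\item For diagonal $t$ we have $t^\natural=\langle t^r,\prod_i\gamma_\psi(t_i)\rangle$ if $m\equiv2\ (4)$, and $t^\natural=\langle t^r,1\rangle$ otherwise. These formulas define a homomorphism on the whole diagonal torus.
\item $\delta^\natural$ depends only on $\delta^r$.
\item If $\delta$ is rational over the number field, $(\delta_\nu^\natural)_\nu$ is the rational lift of $\delta^r$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose first that $r$ is even, so that $-1$ and $2$ are squares. Let $\delta=\delta_1\oplus\delta_2$. The reciprocity law of \cite{BT} for the symbol $\{X,p_{\delta_1}(X),p_{\delta_2}(-X)\}$ over $F(X)$ gives
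\[
(\delta_1,p_{\delta_2}(-\delta_1))_{E_1,2}\,(\delta_2,p_{\delta_1}(-\delta_2))_{E_2,2}=(\det\delta_1,\det\delta_2)_2.
\]
Hence $\epsilon(\delta)=\epsilon(\delta_1)\epsilon(\delta_2)$. In rank one $\epsilon=\gamma_\psi$. Part (1) now follows, for any $r$, from the torus cocycle and $(x,x)_m=1$.

For (2) let $\zeta\in\mu_r(E)$. Its components are squares in $F$, and $\tilde\zeta^r=1$ by diagonalizing $\zeta$. The elements $(\tilde\zeta\tilde\delta)^r$ and $\tilde\delta^r$ therefore differ by $[\zeta,\delta]^{\pm r(r-1)/2}$. This is trivial for odd $r$. For even $r$ it is $(\zeta,\delta)_{E,2}=1$. To check $\epsilon(\zeta\delta)=\epsilon(\delta)$ we may assume that $E$ is a field, and then $\zeta$ is a scalar and a square. Part (3) follows from the product formulas for the Hilbert symbol and the Weil factor.
\end{proof}

\subsection{Unramified representations}\label{unramified}
Let $F$ be non-archimedean, of large residual characteristic, with $\psi$ unramified. Satake parameters and $L$-factors are those of \cite[\S1.8]{Kap}, with $\vartheta=\gamma_\psi$ when $m\equiv2\ (4)$. By Lemma~\ref{lem:power}, the entries of the parameter are the values of the inducing character at the elements $(\varpi^{e_i})^\natural$.

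Let $I\subset K$ be the Iwahori subgroup. For $y\in\Z^N$ with $y_1\geq\dots\geq y_N$, put $u'_y=\delta_B^{1/2}(\varpi^y)1_{I\varpi^yI}/\mathrm{vol}(I)$. Let $u_y$ be the anti-genuine bi-$I$-invariant function supported over $I\varpi^{ry}I$, with value $\delta_B^{1/2}(\varpi^{ry})/\mathrm{vol}(I)$ at $(\varpi^y)^\natural$.

By the Bernstein presentation \cite{Sav,GG}, the Iwahori--Hecke algebras of $\tGL_N$ and $\GL_N$ are isomorphic. The isomorphism is the identity on functions supported over $K$ and takes $u_y$ to $u'_y$. It preserves Satake parameters. It also preserves adjoints, because in both algebras the adjoint of $u_y$ is the same conjugate of $u_{-w_0y}$ by the basis element of the longest Weyl element $w_0$.

We identify $u_y$ and $u_y'$ with the monomial $x^y\in\C[x_1^{\pm1},\dots,x_N^{\pm1}]$. The symmetric polynomials form the center. The weights of this ring on the $I$-fixed vectors of an irreducible unramified representation are orderings of its Satake parameter.

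\begin{lemma}\label{lem:unr}
\begin{enumerate}
\item The parameter of a unitary irreducible unramified genuine representation is stable under $x\mapsto\bar x^{-1}$. It is a union of \emph{strings} $\{x\}\{j\}$, with $x$ of height in $(-\frac12,\frac12)$.
\item On either group, $\theta=\prod_{i<j}(x_j-qx_i)^{N!}$ annihilates every irreducible ramified representation. An irreducible unramified representation has a weight with decreasing heights, and $\theta$ is nonzero at this weight.
\item Suppose $\chi_1\times\dots\times\chi_k$ has parameter $t$ with heights in $(-\frac12,\frac12)$. Let $\Theta_j$ be the exceptional representation of $\tGL_j$ \cite[\S1.11]{Kap}. Then $\Theta_j(t)=\chi_1\Theta_j\times\dots\times\chi_k\Theta_j$ is irreducible, with parameter $t\{j\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The Hecke module is unitary, so the corresponding linear representation is unitary \cite{BM}. Now apply the classification of \cite{Ta1}.

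(2) We may work on the linear group. An irreducible module with weight $x$ embeds in the principal series of $x$. Suppose $\theta(x)\neq0$. Then we can sort $x$ by decreasing height, exchanging only neighbors which induce irreducibly to $\GL_2$. The sorted principal series has a unique irreducible subrepresentation, which is unramified. So $\prod_{i<j}(x_j-qx_i)$ is nilpotent on an irreducible ramified module, whose dimension is at most $N!$. The same embedding gives the second assertion.

(3) The space of $I$-fixed vectors in $\Theta_j(t)$ has dimension $(jk)!/j!^k$. So does that of the irreducible unramified linear representation with parameter $t\{j\}$, which is fully induced from characters of $\GL_j$ by \cite{Zel}. Hence the unramified constituent of $\Theta_j(t)$ accounts for all $I$-fixed vectors. Every constituent of an unramified principal series has such vectors, so there is no other constituent.
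\end{proof}

\subsection{Intertwining operators}\label{operators}
Locally or globally, let
\[
M(s):\tau_1[s/2]\times\tau_2[-s/2]\longrightarrow\tau_2[-s/2]\times\tau_1[s/2]
\]
be the standard operator. A local $M(s)$ does not vanish at any $s$, as one sees from sections supported on the open cell.

An irreducible local representation $\tau$ is the Langlands quotient of $\varrho_1[e_1]\times\dots\times\varrho_j[e_j]$, with $\varrho_i$ tempered and $e_1>\dots>e_j$ \cite{BJ}. Put $e(\tau)=e_1$.

\begin{lemma}\label{lem:localpole}
Let $\tau_1=\tau_2=\tau$ be irreducible and unitary, over a local field. Then $M(s)$ is holomorphic for $\Real(s)>2e(\tau)$ and has a pole at $s=2e(\tau)$.
\end{lemma}
\begin{proof}
First let $\tau=\varrho$ be tempered. The defining integral converges for $\Real(s)>0$. For the pole we use a computation going back to Olshanski \cite{Ol}. Take the section supported on $P\bar U$ whose value at $\left(\begin{smallmatrix}1&\\Y&1\end{smallmatrix}\right)$ is $\phi(Y)v'\otimes v$. Here $\phi\geq0$ is smooth and compactly supported, with $\phi(0)>0$. We have
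\[
\begin{pmatrix}&1\\1&\end{pmatrix}\begin{pmatrix}1&Y^{-1}\\&1\end{pmatrix}=\begin{pmatrix}-Y&1\\&Y^{-1}\end{pmatrix}\begin{pmatrix}1&\\Y&1\end{pmatrix}.
\]
By equivariance under the Levi subgroup, the Levi part in the covering is $(\tilde Yz,\tilde Y^{-1})$, for a fixed lift $z$ of $-1$. Choose $v'$ with $\varrho(z)v'=v$. Evaluating the image of the section at the identity and pairing with $v\otimes v$ gives
\[
\int_{\GL_N}\phi(Y)\,|\langle\varrho(\tilde Y)v,v\rangle|^2\,|\det Y|^{s/r}\,d^*Y.
\]
The squared coefficient is invariant under the scalars $F^{*r}$. So the integral tends to $\infty$ as $s\to0^+$.

In general put $e=e(\tau)$. Since $\tau$ is Hermitian, $\varrho_j\cong\varrho_1$ and $e_j=-e$. Compose $M(s)$ with the surjection from the product of the standard modules, and with the embedding into the product of the opposite modules. The result is the long operator $B(s)$ on a product of $2j$ tempered blocks. It has the same poles as $M(s)$, and it converges for $\Real(s)>2e$.

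Near $s=2e$ write $B(s)=B'(s)B''(s)$, where $B''$ exchanges the two middle blocks. By the tempered case $B''$ has a pole. The image of its leading coefficient is induced from a nonzero subrepresentation of $\varrho_1\times\varrho_1$ and the other blocks. The operator $B'$ converges at $2e$, where it is the long operator for the parabolic subgroup with the middle blocks merged. It is nonzero on that image, again by the open cell. Hence $B$ has a pole.
\end{proof}

Now let $\tau_1,\tau_2$ be genuine cuspidal representations. On vectors unramified outside $S$,
\begin{equation}\label{eq:GK}
M(s)=\frac{L^S(s,\tau_1\times\tau_2^\vee)}{L^S(s+1,\tau_1\times\tau_2^\vee)}\bigotimes_{\nu\in S}M_\nu(s),
\end{equation}
and the $L$-function is meromorphic \cite{Gao}. The poles of $M(s)$ in $\Real(s)>0$ are simple and real, and occur only if $\tau_1\cong\tau_2$. They give square-integrable residues of the Eisenstein series \cite[IV.1.11, IV.3.12]{MW3}.

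\begin{lemma}\label{lem:globalpole}
$L^S(s,\tau_1\times\tau_2^\vee)$ has a pole in $\Real(s)>0$ if and only if $\tau_1\cong\tau_2$. In particular, almost all Satake parameters determine a genuine cuspidal representation up to isomorphism.
\end{lemma}
\begin{proof}
If there is such a pole, there is one $s_0$ for which $s_0+1$ is not a pole. By \eqref{eq:GK} it is a pole of $M(s)$. Conversely, let $\tau_1\cong\tau_2$ have rank $N$. By Lemma~\ref{lem:unr}(1) and Cauchy's identity, the local factor is $\sum_\lambda|s_\lambda(t)|^2q^{-|\lambda|s}$, and the term $\lambda=(1^N)$ is $q^{-Ns}$. So the Dirichlet series has nonnegative coefficients and diverges at $s=1/N$. By Landau's lemma its abscissa is a pole.
\end{proof}

\section{Satake parameters of cuspidal representations}\label{sec:satake}
\subsection{Orbital integrals}
For a regular semisimple $\gamma$ with centralizer $T$ and Weyl discriminant $D(\gamma)$, put
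\[
\Phi(\gamma,f)=|D(\gamma)|^{1/2}\int_{T\backslash\GL_N}f(x^{-1}\gamma x)\,dx.
\]
On the covering this is defined when $\gamma$ lies over $T^r$, by \eqref{eq:comm}. An anti-genuine $f$ on $\tGL_N$ \emph{matches} $f'$ on $\GL_N$ if $\Phi(\delta,f')=\Phi(\delta^\natural,f)$ whenever $\delta^r$ is regular semisimple.

\begin{lemma}\label{lem:match}
\begin{enumerate}
\item Over a non-archimedean field, any $f\in C_c^\infty$ with regular semisimple support has a match.
\item Over $\C$ write $\hat f(\chi)=\tr\Ind(\chi)(f)$. Then $f$ matches $f'$ if and only if $\hat f'$ vanishes off the $r$-th powers and $\hat f'(\chi^r)=C\hat f(\chi)$, for a fixed $C>0$. Any $K$-finite $f\in C_c^\infty$ has a match of the same kind. So does any such $f'$ with $\hat f'$ vanishing off the $r$-th powers.
\item At almost all places, $u_y$ matches $u'_y$ when $y_1>\dots>y_N$.
\item At almost all places, the units of the spherical Hecke algebras match.
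\end{enumerate}
\end{lemma}
\begin{proof}
(1) On each torus, $\Phi(\delta^\natural,f)$ is a Weyl-invariant, locally constant function with compact regular support. Any such family of functions is a family of orbital integrals.

(2) The function $\hat f$ is the Fourier transform of $\Phi(\cdot,f)$. Existence follows from the trace Paley--Wiener theorem \cite{CD}.

(3) For strictly decreasing $y$, each element of $I\varpi^yI$ is $I$-conjugate to an element $t\in\varpi^yT(\mathcal O)$. Moreover $x^{-1}tx\in I\varpi^yI$ exactly when $x\in TI$. So $\Phi(\cdot,u'_y)$ equals $\mathrm{vol}(T(\mathcal O))^{-1}$ on the conjugates of $\varpi^yT(\mathcal O)$, and is zero elsewhere. The same holds for $u_y$ with $(\varpi^y)^\natural T(\mathcal O)$. Now use Lemma~\ref{lem:power}(1).

(4) We use the following theorem of Waldspurger \cite{Wal}. Let $L/F$ be unramified of degree $h$, and let $\kappa$ be an unramified character of $F^*$ of order $h$. Let $u\in\GL_j(\mathcal O_L)\subset\GL_{hj}(\mathcal O)$ be regular semisimple in $\GL_{hj}(F)$, with characteristic polynomial $p$ over $L$. Give the maximal compact subgroups volume one. Then
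\begin{equation}\label{eq:wal}
|D(u)|^{1/2}\int_{T\backslash\GL_{hj}(F)}\kappa(\det x)1_K(x^{-1}ux)\,dx=\pm\,\Phi^{\GL_j(L)}(u,1_{\GL_j(\mathcal O_L)}).
\end{equation}
The sign is $1$ for odd $h$. For even $h$ it is $(-1)^{v(\Res(p,\bar p))}$, where $\Res$ is the resultant and the bar is the automorphism of $L/F$ of order two.

Both orbital integrals in (4) vanish unless $\delta$ is conjugate into $K$, so assume $\delta\in K$. Write $\delta=s_0u_0$, with $s_0$ of finite order prime to $q$ and $u_0$ topologically unipotent. Put $s=s_0^r$ and $u=u_0^r$. Then $F[s]=\prod_iF_i$ with $F_i/F$ unramified, and the centralizer of $s$ is $\prod_i\GL_{n_i}(F_i)$.

We may multiply $\delta$ by $\zeta\in\mu_r(E)$. On the covering this is allowed by Lemma~\ref{lem:power}(2). On the linear side it is allowed by descent to the Levi subgroup in which $\delta$ is elliptic, where $\zeta$ is central. The group $\mu_r$ permutes the irreducible factors of $X^r-s_i$ over $F_i$ transitively. So we may assume that each $L_i=F_i[s_{0,i}]$ is a field, say of degree $h_i$ over $F_i$.

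The ring $\mathcal O[s]$ is a maximal order. Hence $x^{-1}sux\in K$ forces $x$ to lie in the centralizer of $s$ times $K$. The element $\tilde\delta^r$ is the $K$-lift of $su$, and topologically unipotent elements have unique topologically unipotent lifts. By \eqref{eq:comm}, conjugation by $(x_i)$ multiplies the lift of $s$ by $\prod_i\kappa_i(\det x_i)$, with $\kappa_i$ unramified of order $h_i$. Therefore the orbital integral of the unit at $\tilde\delta^r$ is a product of left-hand sides of \eqref{eq:wal}, for the extensions $L_i/F_i$.

The same descent identifies $\Phi(\delta,1_K)$ with the product of the right-hand sides, without the signs. Here we use that $u$ and $u_0$ fix the same lattices and have discriminants of the same absolute value. It remains to see that the product of the signs is $\epsilon(\delta)$. For odd $r$ all the $h_i$ are odd and there is nothing to check.

For even $r$, let $E_i$ be the $i$-th part of $E$. Since $u_0$ is a square,
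\[
\epsilon(\delta)=\prod_i\big(s_{0,i},\mathrm N_{E_i/L_i}p_\delta(-\delta)\big)_{L_i,2}.
\]
Up to sign, the norm is the product of the sums $a+b$ of eigenvalues of $\delta$ with $a\equiv s_{0,i}$. Such a sum is a unit unless $b\equiv-s_{0,i}$, and such $b$ exist exactly when $h_i$ is even. In that case the valuation of the norm is the valuation of the resultant in \eqref{eq:wal}. Also $s_{0,i}^{Q-1}=-1$, where $Q^2$ is the order of the residue field of $L_i$. As $Q\equiv1\ (4)$, we get $s_{0,i}^{(Q^2-1)/2}=-1$. Thus $s_{0,i}$ is not a square, and the signs agree.
\end{proof}

\subsection{Separation of the spectrum}
A \emph{genuine datum} is a pair $(M,\rho)$, with $M$ a standard Levi subgroup of $\GL_N$ and $\rho$ the isomorphism class of a genuine cuspidal representation of $\widetilde M(\A)$. A \emph{linear datum} is a pair $(M,\rho)$ with $\rho$ in the discrete spectrum of $M(\A)$. In both cases $\rho$ is trivial on $A_M$.

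The \emph{parameter} of a representation unramified outside $S$ is $z=(\Lambda,(t_\nu)_{\nu\notin S})$. Here $\Lambda\in\mathfrak h^*_\C/W_\infty$ is the infinitesimal character, multiplied by $r$ on the covering. A datum \emph{passes through $z$ at} $\lambda\in\mathfrak a_{M,\C}^*$ if $\Ind(\rho[\lambda])$ has parameter $z$.

Let $\mathcal N$ be the algebra of $W_\infty$-invariant entire functions of $\Lambda$ which decrease rapidly in vertical strips. Let $\mu\in\mathcal N$ and let $f_\infty\in C_c^\infty$ be $K$-finite. Then there is a $K$-finite Schwartz function $\mu\star f_\infty$ which acts on irreducible representations as $\mu(\Lambda)f_\infty$ does (\cite[\S2]{BLZZ}, after Delorme). Schwartz means that all derivatives decay faster than any power of the matrix norm. By Lemma~\ref{lem:match}(2), this operation preserves matching.

The next lemma is the construction of \cite[\S3]{BLZZ}, carried out for both groups at once.

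\begin{lemma}\label{lem:mult}
Fix $z$. Consider the data of both kinds which are unramified outside $S$, and whose induced representations contain one of finitely many given $K_S$-types. Only finitely many of them pass through $z$. There are a finite set $V$ of places outside $S$ and
\[
\mu\in\mathcal N\otimes\bigotimes_{\nu\in V}\C[x_1^{\pm1},\dots,x_N^{\pm1}]^{S_N},\qquad\mu(z)=1,
\]
which vanishes on the parameters of $\Ind(\rho[\lambda])$ for all the other data and all $\lambda$.
\end{lemma}
\begin{proof}
Let $\Lambda_0$ represent the first component of $z$. Let $\Omega_M(\Lambda)$ be the standard quadratic form, evaluated on the projection of $\Lambda$ orthogonal to $\mathfrak a_{M,\C}^*$. It is constant along a cuspidal datum $(M,\rho)$, and its value is the Casimir eigenvalue of $\rho$ up to normalization.

By \cite{Don}, the number of cuspidal data with $|\Omega_M|\leq X$ grows polynomially in $X$. This applies to the covering, since it splits at infinity and genuine forms of fixed level are forms for fixed arithmetic groups. So there is an entire function $\Psi_M$ of finite order whose zeros are exactly these values, other than the numbers $\Omega_M(w\Lambda_0)$. The function $\prod_{M,w}\Psi_M(\Omega_M(w\Lambda))$ is nonzero at $\Lambda_0$ and vanishes along all but finitely many cuspidal data. The parameters of a linear datum are among those of its cuspidal support, and each support carries finitely many data. Hence only finitely many data remain.

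Suppose a remaining datum $(M,\rho)$ does not pass through $z$, and let $w\in W_\infty$. If $w\Lambda_0\notin\Lambda_\rho+\mathfrak a_{M,\C}^*$, take an affine function which vanishes on this affine space and not at $w\Lambda_0$. Otherwise the Satake parameters differ at some $\nu$. We then take $h(t_\nu)-h(t_{\rho[\lambda(\Lambda)],\nu})$, where $h$ is a suitable symmetric polynomial and $\lambda(\Lambda)$ is the projection of $\Lambda-\Lambda_\rho$ to $\mathfrak a_{M,\C}^*$. For a generic linear combination $g$ of these functions, $\prod_wg(w\Lambda,t)$ is invariant, vanishes along the datum, and is nonzero at $z$.

Multiply all these functions together. Then multiply by $\exp(\langle\Lambda,\Lambda\rangle^j)$ with $j$ large and odd, which gives rapid decrease in vertical strips, and normalize.
\end{proof}

\subsection{The comparison}
\begin{proposition}\label{prop:compare}
Let $N\geq2$. Let $\xi$ be a genuine cuspidal representation of $\tGL_N(\A)$ or a discrete representation of $\GL_N(\A)$. Let $S$ be large and let $z$ be the parameter of $\xi$. Assume there are matching $K$-finite functions $f_S,f'_S\in C_c^\infty$ such that $\xi_S$ has nonzero trace on the one which acts on it. Then some datum other than $(\GL_N,\xi)$ passes through $z$, and this datum is either genuine, or linear with $\lambda$ purely imaginary.
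\end{proposition}
\begin{proof}
Assume the contrary. Take $\mu$ and $V\neq\emptyset$ from Lemma~\ref{lem:mult}, for the $K$-types of $f_S$ and $f_S'$. Fix $\nu_0\in V$ and put $q=q_{\nu_0}$.

\emph{The test functions.} Let $\ell\in\R^N$ list the heights of $t_{\xi,\nu_0}$ in decreasing order. Let $(M,\rho)\neq(\GL_N,\xi)$ be one of the finitely many linear data passing through $z$, say at $\lambda$. Its vector of heights $\ell(\rho)$ is orthogonal to $\mathfrak a_M^*$, because its central character is unitary. Hence
\[
\|\ell\|^2=\|\ell(\rho)\|^2+\|\Real\lambda\|^2>\|\ell(\rho)\|^2.
\]
Choose a strictly decreasing $y\in\Z^N$ with sum zero, such that no proper nonempty subset of its coordinates has sum zero. If there are data as above, take the direction of $y$ so close to that of $\ell$ that
\begin{equation}\label{eq:growth}
R:=q^{\langle y,\ell\rangle}>q^{\|y\|\,\|\ell(\rho)\|}
\end{equation}
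for each of them. Otherwise \eqref{eq:growth} only defines $R$. For integers $b\geq0$ put
\[
f_0=\mu\star\Big(f_S\otimes\bigotimes_{\nu\in V}\theta u_{y_\nu}\otimes\text{units}\Big),\qquad f_b=f_0*u_y^{\,b},
\]
where $u_y$ is placed at $\nu_0$. Define $f_b'$ in the same way. We take the $y_\nu$ so deep in the dominant chamber that all monomials which occur are strictly dominant. By Lemma~\ref{lem:match}, $f_b$ and $f'_b$ are sums of matching products.

A nonzero linear combination of characters of $\Z^N$ cannot vanish on a translate of the chamber. So by Lemma~\ref{lem:unr}(2) we can choose the $y_\nu$ such that the trace of $\xi$ on $f_b$ or $f_b'$ is
\begin{equation}\label{eq:expsum}
\sum_jc_ja_j^b,\qquad\text{with the $a_j$ distinct,}\quad c_1\neq0,\quad|a_1|=R.
\end{equation}
This sequence is not $o(R^b)$.

By Lemmas~\ref{lem:unr}(2) and \ref{lem:mult}, our functions annihilate $\Ind(\rho[\lambda])$ for imaginary $\lambda$, and hence for all $\lambda$, unless the datum passes through $z$. Note that $\theta$ disposes of the data ramified in $V$.

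Average the functions over $A_{\GL_N}$ and restrict them to $\GL_N(\A)^1$. The finite parts have values and supports of size $e^{O(b)}$. Call a quantity \emph{negligible} if it is $O(e^{-Ab})$ for every $A$.

\emph{The support.} Suppose the finite part of $g\in\GL_N(\A)^1$ lies in the support, and the characteristic polynomial of $g$ lies in $F[X]$ and has a proper monic factor $p\in F[X]$. By the choice of $y$, the valuation of $p(0)$ at $\nu_0$ is at least $b-O(1)$ in absolute value. At the other finite places it is bounded, and almost always zero. The product formula now gives
\begin{equation}\label{eq:far}
\|g_\infty\|\geq e^{\eta b}
\end{equation}
for some fixed $\eta>0$ and all large $b$. Here the norm bounds both a matrix and its inverse.

\emph{The elliptic terms.} Let $J_{\rm ell}$ be the contribution to the trace formula of the elements with irreducible characteristic polynomial. On the covering, such an element $\gamma$ contributes only if it commutes with $E_\nu^*$ for all $\nu$, where $E=F[\gamma]$. By \eqref{eq:comm} it is then locally an $r$-th power. Since $\mu_r\subset E$, it has exactly $r$ roots in $E$, and they are pairwise non-conjugate. On the linear side, each contributing $\delta$ has $\delta^r$ regular, by the support at $\nu_0$. So Lemma~\ref{lem:power}(3) gives
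\begin{equation}\label{eq:ell}
J_{\rm ell}(f'_b)=CJ_{\rm ell}(f_b),
\end{equation}
with $C>0$ independent of $b$.

\emph{The covering.} By the decomposition along cuspidal data \cite[II.2.4]{MW3}, $f_b$ acts on $L^2$ through a fixed finite-dimensional space of $\xi$-isotypic cusp forms. This space is zero if $\xi$ is linear. So the kernel $\sum_\gamma f_b(x^{-1}\gamma x)$ is $O(e^{Bb}\|x\|^{-1})$ on a Siegel set, for some $B$.

The elliptic part of the kernel obeys a bound of the same form. Indeed, an elliptic $\gamma$ lies in no proper standard parabolic subgroup. The product formula for its nonzero entries below the diagonal bounds $\|x\|$ by a power of $\|x^{-1}\gamma x\|$, and $f_b$ is Schwartz.

The remaining part of the kernel is therefore $O(e^{Bb}\|x\|^{-1})$ as well. By \eqref{eq:far} it is also $O_A(e^{-Ab}\|x\|^{B'})$ for all $A$, with $B'$ fixed. Together these bounds make it uniformly negligible. Hence $J_{\rm ell}(f_b)$ is, up to a negligible error, a positive multiple of \eqref{eq:expsum} if $\xi$ is genuine, and zero if $\xi$ is linear.

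\emph{The linear group.} By \cite{FL,FLM}, Arthur's trace formula holds for functions of fixed level whose derivatives are all integrable. Its geometric side is $\sum_pJ_p$, summed over characteristic polynomials, and $\sum_p|J_p|$ is continuous for the $L^1$-norms of the derivatives \cite{FL}. The term $J_p$ depends only on the values at elements with characteristic polynomial $p$. For reducible $p$, \eqref{eq:far} lets us cut $f'_b$ off smoothly to the region $\|g_\infty\|\geq e^{\eta b}/2$. So $J(f'_b)-J_{\rm ell}(f'_b)$ is negligible.

The spectral side is a finite sum of integrals over imaginary $\lambda$, of traces of $\Delta(\lambda)\rho_P(\lambda,f'_b)$. Here $\rho_P$ is induced from the discrete spectrum of a Levi subgroup, and $\Delta(\lambda)$ does not depend on the test function. These integrals converge in the trace norm \cite{FLM}.

We have $\rho_P(\lambda,f'_b)=\rho_P(\lambda,f'_0)\rho_P(\lambda,u'_y)^b$, and only data passing through $z$ contribute. For such a datum other than $\xi$, the operator $u'_y$ acts on a local space of dimension at most $N!$. Its norm is bounded independently of $\lambda$, and its eigenvalues are bounded by the right-hand side of \eqref{eq:growth}. By triangularization, its $b$-th power has norm $o(R^b)$ uniformly in $\lambda$. Thus $J(f'_b)$ is, up to $o(R^b)$, equal to \eqref{eq:expsum} if $\xi$ is linear, and to zero if $\xi$ is genuine.

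In both cases \eqref{eq:ell} shows that \eqref{eq:expsum} is $o(R^b)$, a contradiction.
\end{proof}

\subsection{From the covering to the linear group}
\begin{theorem}\label{thm:lift}
Let $\tau$ be a genuine cuspidal representation of $\tGL_N(\A)$. There are a unique factorization $N=dk$ and a unique cuspidal representation $\sigma$ of $\GL_k(\A)$ such that $t_{\tau,\nu}=t_{\sigma,\nu}\{d\}$ for almost all $\nu$. Moreover, $2e(\tau_\nu)<d$ at every place.
\end{theorem}
We call $\sigma$ the \emph{base} of $\tau$ and write $d=d(\tau)$.
\begin{proof}
Uniqueness follows from \S\ref{groups}. We argue by induction on $N$. For $N=1$ take the Hecke character $x\mapsto\omega_\tau(x^\natural)$, where $\omega_\tau$ is the central character. Let $N\geq2$.

We first show that no other genuine datum passes through the parameter of $\tau$. For $M=\GL_N$ this is Lemma~\ref{lem:globalpole}. Otherwise $t_\tau=\bigcup_it_{\tau_i}q^{\lambda_i}$, with $\tau_i$ of smaller rank, and $t_{\tau_i}=t_{\sigma_i}\{d_i\}$ by induction. Choose $i$ maximizing $\Real\lambda_i+(d_i-1)/2$. This maximum is nonnegative, since $\omega_\tau$ is unitary. At $s=\lambda_i+d_i$, all the linear factors of $L^S(s,\tau\times\tau_i^\vee)$ are evaluated in $\Real\geq1$, and one of them has a pole. This contradicts Lemma~\ref{lem:globalpole}.

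Characters of the covering are locally integrable \cite{Li}. So at each finite place of $S$ there is a function with regular support on which $\tau_\nu$ has nonzero trace. Lemma~\ref{lem:match} and Proposition~\ref{prop:compare} now give, at almost all places,
\[
t_\tau=\bigcup_it_{\sigma_i}\{d_i\},
\]
where the $\sigma_i$ are unitary twists of linear cuspidal representations. Put $d=\max d_i$.

The function $L^S(s,\tau\times\tau^\vee)$ is finite and nonzero for $s>d$. At $s=d$ it has a pole of order at least $\#\{i:d_i=d\}$. The pole of $M(s)$ is simple, and the local factors in \eqref{eq:GK} have no zeros. So exactly one index has $d_i=d$, say with $\sigma_i=\sigma$ of rank $k$, and every $M_\nu(s)$ is holomorphic at $d$.

Let $s_0\geq d$ be any pole of $M(s)$. The residue is square-integrable. Hence we can fix an unramified place where, with $t=t_{\tau,\nu}$, the multiset
\[
T=tq^{s_0/2}\cup tq^{-s_0/2}
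\]
is a union of strings as in Lemma~\ref{lem:unr}(1). Let $H$ be the largest height in $t$. The smallest is $-H$, and $2H<d$.

Suppose $s_0>d$. A string through the height $s_0/2+H$ has center below $1/2$, so its length exceeds $s_0+2H>d$. It therefore contains the height $s_0/2+H-d$. This lies strictly between $H-s_0/2$ and $s_0/2-H$, where $T$ has no heights. So $M(s)$ has no pole beyond $d$. By \eqref{eq:GK}, every $M_\nu(s)$ is holomorphic on $[d,\infty)$, and Lemma~\ref{lem:localpole} gives $2e(\tau_\nu)<d$.

Finally take $s_0=d$ and write $t=t_\sigma\{d\}\cup t'$, so that $T=t_\sigma\{2d\}\cup t'q^{\pm d/2}$. The heights of $t'$ lie in $(\frac{1-d}2,\frac{d-1}2)$. Hence exactly $k$ heights of $T$ lie in $(-\frac12,\frac12]$. Each string meets this interval once, so $T$ consists of $k$ strings. If $t'\neq\emptyset$, then $t'q^{d/2}$ has a height $h\in(\frac12,d-\frac12)$. The interval $(h-1,h]$ also contains $k$ heights of $t_\sigma\{2d\}$. But $k$ strings cannot meet it $k+1$ times. Thus $t'=\emptyset$.
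\end{proof}

\subsection{From the linear group to the covering}\label{converse}
Over a local field, the Grothendieck ring of the groups $\GL_N$ is the polynomial ring on the essentially square-integrable representations. Call such a generator, or a character, \emph{good} if its central character is trivial on $\mu_r$. Call a representation \emph{relevant} if its expansion contains a monomial in good generators. Setting the other generators to zero is a homomorphism to a domain. So products of relevant representations are relevant.

\begin{lemma}\label{lem:relevant}
If $\Pi$ is relevant, there are matching $K$-finite $f,f'\in C_c^\infty$ with $\tr\Pi(f')\neq0$.
\end{lemma}
\begin{proof}
Over $\C$ the good characters are the $r$-th powers. By \cite{CD} we can prescribe $\hat f'$ at finitely many Weyl orbits, and Lemma~\ref{lem:match}(2) applies.

Over a non-archimedean field, choose a good monomial in $\Pi$ with the fewest factors, and let $M$ be its Levi subgroup. For $\delta$ elliptic in $M$ with $\delta^r$ regular, consider
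\begin{equation}\label{eq:avg}
\sum_\zeta|D(\zeta\delta)|^{1/2}\Theta_\Pi(\zeta\delta).
\end{equation}
Here $\Theta_\Pi$ is the character and $\zeta$ runs over the $r$-torsion of the center of $M$. By the formula for induced characters, a monomial contributes only if a conjugate of its Levi subgroup contains $M$. The sum over $\zeta$ then kills it unless it is good. What remains is a nontrivial combination of normalized characters of essentially square-integrable representations of $M$. These are linearly independent on the elliptic set, by the orthogonality relations. So \eqref{eq:avg} is nonzero at some $\delta$.

Take $f$ supported over a small neighborhood of $\delta^r$, nonzero and nonnegative near $\delta^\natural$. Let $f'$ be given by Lemma~\ref{lem:match}(1). By the Weyl integration formula and Lemma~\ref{lem:power}(2), $\tr\Pi(f')$ is a positive multiple of \eqref{eq:avg}.
\end{proof}

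\begin{theorem}\label{thm:onto}
Every cuspidal representation $\sigma$ of $\GL_k(\A)$ is the base of a genuine cuspidal representation $\tau$, unique up to isomorphism. If $l\geq2$ and $\sigma\{l\}$ is relevant at every place, then $d(\tau)\leq l$.
\end{theorem}
\begin{proof}
Uniqueness follows from Lemma~\ref{lem:globalpole}. Suppose $\sigma\{l\}$ is everywhere relevant, and apply Proposition~\ref{prop:compare} to it. By \S\ref{groups}, no other linear datum passes through its parameter at an imaginary $\lambda$. So a genuine datum does. By Theorem~\ref{thm:lift} and \S\ref{groups}, each factor of this datum has base $\sigma$ and $d\leq l$.

It remains to show that $\sigma\{r\}$ is everywhere relevant. Its local components are products of Speh representations $U(\Delta,r)$, with $\Delta$ essentially square-integrable. Each of these is an $r\times r$ determinant $\det(\Delta_{ij})$ in the Grothendieck ring \cite{Ta2}.

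In the non-archimedean case, let $\Delta$ come from a segment of length $a$. Then $\Delta_{ij}$ comes from a segment of length $a+j-i$ on the same cuspidal line, whose endpoints determine $i$ and $j$. It equals $1$ for length zero and $0$ for negative length. Distinct permutations give distinct monomials, when these are nonzero. The permutation $j\equiv i-a\ (r)$ gives lengths which are divisible by $r$ and exceed $-r$. So its monomial is nonzero and good.

Over $\C$, with $\Delta=z^p\bar z^{p'}$, we have $\Delta_{ij}=z^{p+(r+1)/2-i}\bar z^{p'+(r+1)/2-j}$. Exactly one permutation gives a good monomial, namely $j\equiv i-p+p'\ (r)$.
\end{proof}

\section{Representations of type $(rk,c)$}\label{sec:speh}
\subsection{Definition, and a local-global principle}
Recall the notions of \cite[\S\S1.13, 2.1]{Kap}. Let $V_{(c^a)}\subset\GL_{ac}$ be the unipotent radical with $a$ blocks of size $c$, with the character $\psi(\sum_i\tr v_{i,i+1})$. A local representation is of \emph{type $(a,c)$} if its space of equivariant functionals for this pair is one-dimensional, and it has no functional attached to an orbit with a part larger than $a$. Globally one requires the corresponding nonvanishing and vanishing of Fourier coefficients, together with type $(a,c)$ at the unramified places.

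For a composition $\lambda$, let $\psi_\lambda$ be the character of the upper unipotent subgroup which is $\psi$ on the simple roots within the blocks of $\lambda$, and trivial on the others. Let $J_\lambda$ be the corresponding twisted Jacquet functor.

\begin{proposition}\label{prop:propagate}
Let $\E$ be an irreducible genuine square-integrable automorphic representation of $\tGL_{ac}(\A)$. Assume that at almost all places $\dim J_{(a^c)}(\E_\nu)=1$, and $J_\lambda(\E_\nu)=0$ whenever $\lambda$ has a part larger than $a$.
\begin{enumerate}
\item The $\psi_{(a^c)}$-coefficient and the coefficient along $V_{(c^a)}$ are nonzero on $\E$.
\item Suppose also that each archimedean component has at most one continuous $\psi_{(a^c)}$-functional, up to scaling. Then $\E_\nu$ is of type $(a,c)$ at every finite place.
\end{enumerate}
\end{proposition}
\begin{proof}
Put $N=ac$. For a word $w\in\{0,1\}^j$, consider the unipotent radical of type $(N-j,1^j)$ with the character $\psi(\sum_iw_iu_{N-i,N-i+1})$. Let $\ell_w$ be the corresponding Fourier coefficient on the smooth vectors of $\E$. Fix a nonempty finite set $\Sigma$ of finite places and write $\E=\E_\Sigma\otimes\E^\Sigma$. Let $J_w$ be the corresponding twisted Jacquet module of $\E_\Sigma$.

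Call $w$ \emph{faithful} if any $v\in\E_\Sigma$ with $\ell_w(v\otimes\E^\Sigma)=0$ has image zero in $J_w$. The empty word is faithful. Let $U$ be the abelian unipotent group in column $N-j$. The group $\GL_{N-j-1}(F)$ acts transitively on the nontrivial characters of $U(F)\backslash U(\A)$. We prove two rules.

\emph{If $w$ is faithful, so is $w1$.} Suppose $\ell_{w1}(v\otimes\E^\Sigma)=0$. Choose a compact open subgroup $C\subset\GL_{N-j-1}(F_\Sigma)$ with a lift fixing $v$. Choose a compact open $U_0\subset U(F_\Sigma)$ so large that any character agreeing with $\psi$ on $U_0$ lies in the $C$-orbit of $\psi$. Let $v_0$ be the average of $v$ over $U_0$ against $\psi^{-1}$.

Expand $\ell_w(v_0\otimes v')$ along $U$. Only characters agreeing with $\psi$ on $U_0$ occur. By weak approximation in the stabilizer of $\psi$, each is the translate of $\psi$ by some $\gamma\in\GL_{N-j-1}(F)$ with $\gamma_\Sigma\in C$. Up to a root of unity, its coefficient is $\ell_{w1}(v\otimes\gamma^\Sigma v')=0$. Hence $v_0$ vanishes in $J_w$. As $v$ and $v_0$ have the same image in $J_{w1}$, the rule follows.

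\emph{If $w$ is faithful and $\ell_{w1}=0$, then $w0$ is faithful.} Indeed, the expansion along $U$ gives $\ell_{w0}=\ell_w$, and $J_{w0}$ is a quotient of $J_w$.

A word with a nonzero local module extends to a word of length $N-1$ with a nonzero module. So the hypothesis at one good place gives $\ell_w=0$ whenever $w$ contains $a$ consecutive ones. The two rules now show that the word $1^{a-1}01^{a-1}0\cdots01^{a-1}$, which defines $\psi_{(a^c)}$, is faithful. Denote its coefficient by $\ell$.

Take $\Sigma$ to be one good place. Then $\ell\neq0$, while the $\psi_\lambda$-coefficients with a part larger than $a$ vanish. By the root exchange lemma of Cai recalled in \cite[\S1.13]{Kap}, these two facts imply that the coefficient along $V_{(c^a)}$ is nonzero. This proves (1).

For (2), let $\Sigma$ contain all the exceptional finite places. By uniqueness outside $\Sigma$, we have $\ell=\ell_\Sigma\otimes\ell^\Sigma$. Faithfulness says that $\ell_\Sigma$ is injective on $\bigotimes_{\nu\in\Sigma}J_{(a^c)}(\E_\nu)$. So each factor is one-dimensional. If $c>1$, the word $1^a$ is faithful and its coefficient vanishes. Taking $\Sigma=\{\nu\}$, we find that $J_\lambda(\E_\nu)=0$ whenever the last part of $\lambda$ exceeds $a$.

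We now use the theorem of M\oe glin and Waldspurger \cite{MW1}, extended to coverings in any residual characteristic in \cite{Pat}. It states that if an orbit is maximal among those admitting a nonzero degenerate Whittaker model, then all degenerate Whittaker models attached to it have the same dimension. The models $J_\lambda$, for any ordering of the parts, are among them. Hence no maximal orbit of $\E_\nu$ has a part larger than $a$. Therefore $(a^c)$ is the unique maximal orbit, and the model along $V_{(c^a)}$ has dimension $\dim J_{(a^c)}(\E_\nu)=1$.
\end{proof}

\subsection{Global construction of $(rk,c)$ representations}\label{residue}
Let $\sigma$ be a cuspidal representation of $\GL_k(\A)$. Let $\tau$ be the representation with base $\sigma$, and put $d=d(\tau)$. For $l\geq1$ consider the Eisenstein series induced from $\tau[\lambda_1]\times\dots\times\tau[\lambda_l]$. Multiply it by $\prod_i(\lambda_i-\lambda_{i+1}-d)$, and let $\mathcal L_l$ be the space of its values at
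\[
\lambda_i=d\,(\tfrac{l+1}2-i).
\]
For $d=1$ this is the construction of \cite{Suz,Kap}.

\begin{lemma}\label{lem:residue}
The space $\mathcal L_l$ is well defined, nonzero, square-integrable and irreducible. At each place it is the Langlands quotient of $\tau_\nu[\lambda_1]\times\dots\times\tau_\nu[\lambda_l]$, which is the image of the long intertwining operator. At almost all places it is $\Theta_{dl}(t_{\sigma,\nu})$.
\end{lemma}
\begin{proof}
Since $2e(\tau_\nu)<d$, the local induced representation is a quotient of a standard module. So the local operators are holomorphic, and the long one has irreducible image \cite{BJ}.

The cuspidal constant term of the series is $\sum_wM(w,\lambda)$. The function $L^S(s,\tau\times\tau^\vee)$ has a simple pole at $d$, and is finite and nonzero for $s>d$. By \eqref{eq:GK}, each term becomes holomorphic after the multiplication, and only the long element survives. The series then becomes holomorphic too, and its value is determined by this constant term \cite[I.3.4, IV.1]{MW3}. Thus $\mathcal L_l$ is the tensor product of the local images. Its only cuspidal exponent is negative, so it is square-integrable \cite[I.4.11]{MW3}. Its Satake parameters are $t_{\sigma,\nu}\{dl\}$, and Lemma~\ref{lem:unr}(3) applies.
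\end{proof}

\begin{theorem}\label{thm:speh}
The integer $d$ divides $r$. For each $c\geq1$, the representation $\E_{\sigma,c}=\mathcal L_{rc/d}$ of $\tGL_{rkc}(\A)$ is of type $(rk,c)$, globally and at every place. At almost all places it is $\Theta_{rc}(t_{\sigma,\nu})$.
\end{theorem}
\begin{proof}
By \cite[\S2.2]{Kap}, $\Theta_{rc}(t_{\sigma,\nu})$ satisfies the local hypothesis of Proposition~\ref{prop:propagate} with $a=rk$. Apply part (1) to $\mathcal L_r$, with $c=d$. The nonzero $\psi_{((rk)^d)}$-coefficient factors through the constant term of type $((rk)^d)$. A nonzero constant term of $\mathcal L_r$ must have block sizes divisible by $dk$, the rank of $\tau$. Hence $d\mid r$.

Put $h=r/d$ and let $\nu$ be complex. The covering splits, and $\tau_\nu$ is the Langlands quotient of a principal series with characters $\chi_1,\dots,\chi_{dk}$. By Theorem~\ref{thm:lift}, their exponents with respect to $|\cdot|_\nu$ are less than $1/(2h)$ in absolute value. So the $rk$ characters
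\[
\eta_{ij}=\chi_i|\cdot|^{((h+1)/2-j)/h},\qquad1\leq j\leq h,
\]
have exponents in $(-\frac12,\frac12)$. They form a Hermitian family, so they induce an irreducible unitary generic representation of $\GL_{rk}(\C)$.

By Lemma~\ref{lem:residue}, the Langlands data of $(\E_{\sigma,c})_\nu$ are the characters $\eta_{ij}|\cdot|^{(c+1)/2-p}$, $1\leq p\leq c$. Hence it is the linear Speh representation attached to $c$ copies of that generic representation, namely the product of the characters $\eta_{ij}\circ\det$ of $\GL_c$. This is of type $(rk,c)$ by \cite{CFGoK}, and it has a unique $\psi_{((rk)^c)}$-functional by \cite{AGS}. Proposition~\ref{prop:propagate} now gives the finite places and the global nonvanishing. Global vanishing follows from local vanishing.
\end{proof}

\subsection{The two conjectures}
\begin{theorem}\label{thm:conj}
Let $\tau$ be a genuine cuspidal representation of $\tGL_N(\A)$. If $d(\tau)=1$ then \textup{(K1)} and \textup{(K2)} hold. If $d(\tau)>1$ then \textup{(K2)} fails. For each prime $p\mid\gcd(r,N)$ there is a $\tau$ with $d(\tau)=p$. Consequently the conjectures hold for all $\tau$ if and only if $\gcd(r,N)=1$.
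\end{theorem}
\begin{proof}
Suppose $d=1$. Then (K1) follows from Theorem~\ref{thm:lift} and Lemmas~\ref{lem:localpole} and \ref{lem:residue}. Also $L^S(s,\tau\times\tau^\vee)=L^S(s,\sigma\times\sigma^\vee)$, which gives (K2). If $d>1$, the pole at $s=d$ contradicts (K2). Since $d\mid\gcd(r,N)$, only the existence statement remains.

Put $k=N/p$. Let $E/F$ be the cyclic extension of degree $k$ attached to $\kappa^r$, where $\kappa$ is a Hecke character of order $rk$. Consider the compact subgroup $C=\prod_wC_w$ of $\A_E^*$. Here $C_w=\mu_r$ if $w$ lies over a completely split place, which includes the archimedean places, and $C_w=\mathcal O_w^*$ otherwise. Then $C\cap E^*=\mu_r$.

Choose finite places $w_1,w_2$ over two distinct completely split places, and a character $\omega$ of $\mu_r$ of order $p$. The character $x\mapsto\omega(x_{w_1}/x_{w_2})$ of $C$ is trivial on $C\cap E^*$. So it extends to a unitary Hecke character $\eta$. No nontrivial automorphism of $E/F$ fixes $\eta$. Hence its automorphic induction $\sigma$ is cuspidal, and it is given by local induction at all places \cite{AC,Hen}.

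Each $\sigma_\nu$ is a principal series. At the completely split places its characters are the $\eta_w$. Elsewhere they are unramified twists of powers of $\kappa_\nu^r$. So they are all good, except for $\eta_{w_1}$ and $\eta_{w_2}$, whose $p$-th powers are good.

At a finite place, the expansion of a character $\chi\circ\det$ of $\GL_p$ contains the Steinberg representation twisted by $\chi$, which is good when $\chi^p$ is. At a complex place, the identity permutation gives a good monomial when $\chi$ is good. Thus $\sigma\{p\}$ is everywhere relevant. By Theorem~\ref{thm:onto}, $\sigma$ is the base of some $\tau$ with $d\leq p$.

The Hecke characters $\omega_\sigma^d$ and $x\mapsto\omega_\tau((xI)^\natural)$ agree at almost all places, hence everywhere. The second is good at each place, by Lemma~\ref{lem:power}. But $\omega_\sigma$ has order $p$ on $\mu_r$ at the place below $w_1$. So $d=p$, and $\tau$ has rank $N$.
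\end{proof}

\section{The construction}\label{sec:integral}
\subsection{The global integral}
Put $c=2n$, $G=\Sp_c$ and $H=\Sp_{2rkc}$, and let $P\subset H$ be the Siegel parabolic subgroup. We take from \cite[\S\S1.3--1.6, 3.1, 3.2]{Kap} the unipotent groups $U_0\subset U$, the character $\psi_U$, the element $\delta\in H(F)$, the involution $\iota$, and the embedding $(g_1,g_2)$ of $G\times G$. We use the lifts to the coverings fixed there, and omit them from the notation.

Let $\sigma$ be a cuspidal representation of $\GL_k(\A)$. Let $f$ be a standard $K$-finite section of
\[
\Ind_{\widetilde P(\A)}^{H^{(m)}(\A)}(\E_{\sigma,c}[s]),
\]
and let $E(\cdot;s,f)$ be its Eisenstein series. Our $s$ is $r(rkc+1)$ times the variable of \cite{Kap}. For cusp forms $\varphi_1,\varphi_2$ in a genuine cuspidal representation $\pi$ of $G^{(m)}(\A)$, define
\[
Z(s,\varphi_1,\varphi_2,f)=\int\limits_{(G(F)\backslash G(\A))^2}\ \int\limits_{U(F)\backslash U(\A)}\varphi_1(g_1)\overline{\varphi_2({}^\iota g_2)}\,E(u(g_1,g_2);s,f)\,\psi_U(u)\,du\,dg_1\,dg_2.
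\]
Let $(\mathsf R,\mathsf R')$ be $(\wedge^2,\mathrm{Sym}^2)$ for odd $m$, and $(\mathrm{Sym}^2,\wedge^2)$ for even $m$. Put
\begin{equation}\label{eq:b}
b(s,\sigma_\nu)=\big[L(s+rn+\tfrac12,\sigma_\nu)\big]\prod_{j=1}^{rn}L(2s+2j,\sigma_\nu,\mathsf R)\,L(2s+2j-1,\sigma_\nu,\mathsf R').
\end{equation}
Factors in square brackets occur only for odd $m$.

\begin{theorem}\label{thm:main}
For all $\pi$ and $\sigma$, the integral $Z(s,\varphi_1,\varphi_2,f)$ converges absolutely away from the poles of the series and is meromorphic on $\C$. For decomposable data and $\Real(s)\gg0$ it is the product over all places of the integrals \eqref{eq:local}. If $S$ is large and the data are normalized and unramified outside $S$, then
\[
Z(s,\varphi_1,\varphi_2,f)=\frac{L^S(s+1/2,\pi\times\sigma)}{b^S(s,\sigma)}\prod_{\nu\in S}Z_\nu(s,\omega_\nu,f_\nu).
\]
For every genuine cuspidal $\tau$, identity \eqref{eq:shift} holds with $\sigma$ the base of $\tau$. If $d(\tau)=1$, the integral is the one attached to $\pi\times\tau$ in \cite{Kap}.
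\end{theorem}

The last two assertions follow from Theorem~\ref{thm:lift} and \S\ref{residue}. The others are proved in the next two subsections.

\subsection{Obtaining the Euler product}
Convergence and continuation follow from the rapid decay of cusp forms and the moderate growth of the series. The unfolding in \cite[\S3.2]{Kap} uses two properties of the inducing representation. The first is the vanishing of its coefficients on orbits with a part larger than $rk$. The second is the invariance of its $(rk,c)$ coefficient under the diagonal $\mathrm{SL}_c(\A)$, which is proved in \cite[\S2.1]{Kap} for every $(rk,c)$ representation. See also \cite{Cai} for the unfolding with a general inducing representation.

By Theorem~\ref{thm:speh} the unfolding applies to $\E_{\sigma,c}$. For $\Real(s)\gg0$ it gives
\[
Z(s,\varphi_1,\varphi_2,f)=\int_{G(\A)}\int_{U_0(\A)}\langle\varphi_1,\pi(g)\varphi_2\rangle\,f_{\mathcal W}(\delta u_0(1,{}^\iota g),s)\,\psi_U(u_0)\,du_0\,dg,
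\]
where $f_{\mathcal W}$ is the composition of $f$ with the $(rk,c)$ coefficient.

This coefficient is nonzero, and its local analogs are unique at every place. So $f_{\mathcal W}=\prod_\nu f_\nu$ for decomposable $f$. Likewise $\langle\varphi_1,\pi(g)\varphi_2\rangle=\prod_\nu\omega_\nu(g_\nu)$, with $\omega_\nu$ a matrix coefficient of $\pi_\nu^\vee$. Hence $Z$ is the product of the integrals
\begin{equation}\label{eq:local}
Z_\nu(s,\omega_\nu,f_\nu)=\int_{G(F_\nu)}\int_{U_0(F_\nu)}\omega_\nu(g)\,f_\nu(\delta u_0(1,{}^\iota g),s)\,\psi_U(u_0)\,du_0\,dg.
\end{equation}
By \cite[\S3.2]{Kap} each of them is nonzero for suitable data, and at a finite place it can be made equal to $1$.

\subsection{The local factors with unramified data}
Fix $\nu\notin S$ and drop it from the notation. Let $\tau'$ be the genuine unramified principal series of $\tGL_k$ with parameter $t_\sigma$. It need not be a component of a cuspidal representation. This does not matter, because the computation in \cite[\S4]{Kap} is local. Its hypotheses, listed in \cite[\S4.1]{Kap}, are the following.
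\begin{itemize}
\item $\tau'$ is an irreducible unramified subrepresentation of a principal series.
\item $L(s,\tau'\times\tau'^\vee)$ has no pole in $\Real(s)\geq1$.
\item For $l\leq c$, the representation $\tau'[\frac{1-rl}2]\times\dots\times\tau'[\frac{rl-1}2]$ has a unique irreducible unramified subrepresentation, and it is of type $(rk,l)$.
\end{itemize}
The heights of $t_\sigma$ lie in $(-\frac12,\frac12)$. This gives the second hypothesis, and the first by Lemma~\ref{lem:unr}(3). The representation in the third can be written as a principal series with decreasing heights. So its unique irreducible subrepresentation is unramified. By Lemma~\ref{lem:unr}(3) it is $\Theta_{rl}(t_\sigma)$, which is of type $(rk,l)$. For $l=c$ this is the local component of $\E_{\sigma,c}$.

Write $\pi$ as a quotient of the representation induced from a representation $\pi_n$ of $\tGL_n$. The reductions of \cite[\S\S4.1--4.4]{Kap} give
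\[
Z(s,\omega,f)=\mathsf d(s)\,\frac{L(s+\frac12,\pi_n\times\sigma)\,L(s+\frac12,\pi_n^\vee\times\sigma)}{\prod_{j=1}^{rn}L(2s+j,\sigma\times\sigma)}.
\]
Here $\mathsf d(s)$ is the Gindikin--Karpelevich factor of the Siegel intertwining operator of $\Sp_{2rkn}^{(m)}$, at the parameter $t_\sigma\otimes B$ with $B=\{q^{-s-j+1/2}\}_{j=1}^{rn}$.

The dual group is odd orthogonal for odd $m$ and symplectic for even $m$. So the adjoint action on the dual nilradical is $[\mathrm{st}\,\oplus]\,\mathsf R$. We have
\[
\mathsf R(t_\sigma\otimes B)=\big(\mathsf R(t_\sigma)\otimes\mathrm{Sym}^2B\big)\oplus\big(\mathsf R'(t_\sigma)\otimes\wedge^2B\big).
\]
The formula of \cite{Gao} then telescopes to
\[
\mathsf d(s)=\left[\frac{L(s+\frac12,\sigma)}{L(s+rn+\frac12,\sigma)}\right]\prod_{j=1}^{rn}\frac{L(2s+2j-1,\sigma,\mathsf R)\,L(2s+2j,\sigma,\mathsf R')}{L(2s+rn+j,\sigma\times\sigma)}.
\]
Finally $L(s,\sigma\times\sigma)=L(s,\sigma,\mathsf R)L(s,\sigma,\mathsf R')$ and $L(s,\pi\times\sigma)=L(s,\pi_n\times\sigma)[L(s,\sigma)]L(s,\pi_n^\vee\times\sigma)$. Therefore $Z(s,\omega,f)=L(s+\frac12,\pi\times\sigma)/b(s,\sigma)$. This completes the proof of Theorem~\ref{thm:main}.\qed

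\begin{remark}
For even $m$, the adjoint action is recorded as $\wedge^2$ at the end of \cite[\S4.1]{Kap}, whereas a symplectic dual group gives $\mathrm{Sym}^2$. For this reason the two squares in \eqref{eq:b} are interchanged, for even $m$, relative to the formula stated there. The numerator is unaffected.
\end{remark}

\end{document}
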